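\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{\it Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Exp}{\mathbb E}
\DeclareMathOperator{\Prob}{\mathbb P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{{\bf Fredholm Determinants and the Maximal Deviation\\
of Random Young Tableaux from the Limit Shape}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the exact rate of uniform convergence in the limit shape theorem
for Plancherel measure. In rotated coordinates, the largest distance between
a random Young diagram with $n$ boxes and the limit curve is
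$(1/\pi+o(1))\log n$. If the maximum is also taken over all the diagrams
which make up the random Young tableau, the constant becomes $\sqrt2/\pi$.
In both cases all moments converge. The proof rests on an estimate for the
Fredholm determinant attached to a pair of projections.
\end{abstract}

\section{Introduction}\label{sec-intro}

In \cite{LS} and \cite{VK}, Logan and Shepp, and Vershik and Kerov, determined
the shape of a large Young diagram under Plancherel measure. For a partition
$\lambda$ and $x\in\Z$, set
\begin{equation}
 N_\lambda(x)=\#\{i\ge1:\lambda_i-i\ge x\},\qquad \lambda(x)=x+2N_\lambda(x),
\end{equation}
and extend $\lambda(x)$ to $\R$ by linear interpolation. Its graph is the
boundary of the diagram, rotated by $45$ degrees. The function $\lambda(x)$ is
$1$-Lipschitz, equals $|x|$ for large $|x|$, and increases when boxes are added.
Transposing the diagram replaces $x$ by $-x$. The limit curve is
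\begin{equation}\label{omega}
 \omega_t(x)=\frac1\pi\int_0^\pi|2t\cos\theta-x|\,d\theta=
 \begin{cases}
 \frac2\pi\bigl(x\arcsin\frac{x}{2t}+\sqrt{4t^2-x^2}\bigr),&|x|<2t,\\
 |x|,&|x|\ge2t.
 \end{cases}
\end{equation}
Let $\lambda^{(m)}$ be the Robinson--Schensted shape of the first $m$ terms of a
sequence of independent uniform random variables. Then $\lambda^{(n)}$ has the
Plancherel distribution, and $\lambda^{(1)}\subset\dots\subset\lambda^{(n)}$ is
the recording tableau of a uniform random permutation of $n$ letters. Put
\begin{equation}
 \Delta_m(x)=\lambda^{(m)}(x)-\omega_{\sqrt m}(x).
\end{equation}
The limit shape theorem states that $\max_x|\Delta_n(x)|=o(\sqrt n)$ in
probability. The problem solved in this paper is to find the true size of this
maximum.

Vershik and Kerov obtained the bound $O(n^{1/3})$ in \cite{VK2}. Kerov's central
limit theorem \cite{IO} shows that smooth averages of $\Delta_n$ are of order one,
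and Bogachev and Su \cite{BS} proved that at a single point of the bulk $\Delta_n$
is asymptotically Gaussian, with variance of order $\log n$. Guionnet and Huang
\cite{GH} proved rigidity, up to arbitrarily small powers of the size, for discrete
$\beta$-ensembles. An upper bound $O(\log n)$, with a constant which is not sharp,
can be read off from the determinantal structure found in \cite{BOO,Jo}.

Sharp constants are known for the analogous problem in random matrix theory.
The leading order was found in \cite{ABB} for random unitary matrices, in
\cite{CFLW} for unitarily invariant Hermitian matrices, and in \cite{BLZ} for Wigner
matrices and $\beta$-ensembles. Lower order terms for the circular ensembles are in
\cite{PZ,CMN}, and a space-time version is in \cite{BF}. These results concern
continuous spectra and do not apply to partitions. As far as we know, the sharp
constant has not been determined for either the diagram or the tableau. We will show
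that
\begin{equation}\label{intro-main}
 \frac{\max_x|\Delta_n(x)|}{\log n}\to\frac1\pi,\qquad
 \frac{\max_{m\le n}\max_x|\Delta_m(x)|}{\log n}\to\frac{\sqrt2}\pi .
\end{equation}
The maxima are over all real $x$, so the edges of the diagram are included.

Our starting point is the paper \cite{BDR} of Baik, Deift and Rains. Let
$\varphi(z)=e^{t(z^{-1}-z)}$, and for $x\in\Z$ let $K_x$ be the operator on
$L^2(\{|z|=1\},dz)$ with kernel
\begin{equation}
 K_x(z,w)=\frac{1-z^x\varphi(z)w^{-x}\varphi(w)^{-1}}{2\pi i(z-w)} .
\end{equation}
It is the difference of two orthogonal projections. Let $S_x$ be the restriction to
$\{x,x+1,\dots\}$ of the discrete Bessel kernel $S$ of Section~\ref{sec-fred}.
Theorem 2.1 of \cite{BDR} states that
\begin{equation}\label{BDR}
 \det(1-sK_x)=(1+s)^x\det(1-s^2S_x),\qquad s\ne-1 .
\end{equation}
The point of view in \cite{BDR} is that these determinants are much easier to
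analyze for $s^2<1$ than at $s=1$, and that they still control every row of the
diagram. For $s^2=1-e^\gamma$, the determinant on the right is the exponential
moment $\Exp e^{\gamma N(x)}$ under Poissonized Plancherel measure. In \cite{BDR}
a Riemann--Hilbert analysis bounds it at leading exponential order. The maximum is
governed by the next term:
\begin{equation}\label{intro-det}
 \log\det\bigl(1-(1-e^\gamma)S_x\bigr)
 =\gamma\,\frac{\omega_t(x)-x}2+\Bigl(\frac{\gamma^2}{4\pi^2}+o(1)\Bigr)\log t,
 \qquad 0<x\le(2-\epsilon)t .
\end{equation}
We need \eqref{intro-det} for arbitrarily large fixed real $\gamma$, for test
functions living on many scales, and in a form which is uniform up to the edge.

We obtain the first term from \eqref{BDR}. For the second we keep the picture of a
pair of projections, but use an operator inequality (Theorem~\ref{thm-gauss}) in
place of the Riemann--Hilbert problem. The inequality is based on splitting a test
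function into two triangular parts which almost commute. This device goes back to
operator proofs of the strong Szeg\H o theorem, and related splittings give central
limit theorems in \cite{BD,DL}. Passing from exponential moments to the maximum is
done by the multiscale second moment method \cite{BDG,Ki}, in the weighted form of
\cite{Be}. Determinants like \eqref{intro-det} were used for rigidity bounds in
\cite{CFLW,CC}.

We obtain the following results:
\begin{enumerate}
\item[(R1)] The limits \eqref{intro-main}, for each sign of the deviation and with
convergence of all moments (Theorem~\ref{thm-main}).
\item[(R2)] The number of points at which the deviation exceeds a given fraction of
its maximum (Theorem~\ref{thm-main}).
\item[(R3)] The sharp rigidity estimate for the rows in the bulk
(Corollary~\ref{cor-rows}).
\end{enumerate}

Section~\ref{sec-fred} contains the operator estimates. In Section~\ref{sec-max} we
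deduce the main theorem from two tail estimates, which are established in
Section~\ref{sec-tail}. These in turn rely on the asymptotics of exponential moments,
derived in Section~\ref{sec-exp}, and on a two-time estimate, derived in
Section~\ref{sec-two}. The rows are treated in Section~\ref{sec-rows}.

The letters $C,c$ denote positive constants which depend only on parameters declared
to be fixed. We write $\|\cdot\|$ and $\|\cdot\|_2$ for the operator and
Hilbert--Schmidt norms.

\section{Fredholm determinants and pairs of projections}\label{sec-fred}

Let $\mathcal N$ be a Poisson process of rate one, independent of the
$\lambda^{(m)}$, and set
\begin{equation}
 \mu_t=\lambda^{(\mathcal N(t^2))},\qquad D_t(x)=\mu_t(x)-\omega_t(x).
\end{equation}
Write $J_\nu=J_\nu(2t)$ and $J'_\nu=J_\nu'(2t)$ for the Bessel function and its
derivative. The vectors $\psi_j(x)=J_{x+j}$, $j\in\Z$, are the Fourier coefficients of
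$z^{-j}\varphi(z)^{-1}$, so they form an orthonormal basis of $\ell^2(\Z)$. Let $X$ be
multiplication by $x$, let $(U\psi)(x)=\psi(x+1)$, and put $H=t(U+U^{-1})-X$. The
recurrence $\nu J_\nu=t(J_{\nu+1}+J_{\nu-1})$ gives
\begin{equation}\label{HU}
 H\psi_j=j\psi_j,\qquad U\psi_j=\psi_{j+1}.
\end{equation}
Let $S$ be the orthogonal projection onto the span of $\{\psi_j\}_{j\ge1}$. By
\cite{BOO,Jo}, the set $\{(\mu_t)_i-i\}_{i\ge1}$ is a determinantal point process
with kernel $S$, and
\begin{equation}\label{CD}
 S(x,x')=t\,\frac{J_xJ_{x'+1}-J_{x+1}J_{x'}}{x-x'},\qquad x\ne x'.
\end{equation}

A \emph{test function} is a bounded real function $f$ on $\Z$ which vanishes on a
negative half-line. We identify it with a multiplication operator; then $fS$ is trace
class. Let $L_t(f)=\sum_if((\mu_t)_i-i)$ and $\bar L_t(f)=L_t(f)-\Exp L_t(f)$, and
define
\begin{align}
 \Lambda(f)&=\log\Exp e^{\bar L_t(f)}=\log\det\bigl(1+(e^f-1)S\bigr)-\tr fS,\\
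 \sigma(f)^2&=\|(1-S)fS\|_2^2=\sum_{x>x'}(f(x)-f(x'))^2S(x,x')^2\le\tr f^2S .
 \label{sigma}
\end{align}
Thus $\sigma$ is a seminorm, and $\sigma(f)^2$ is the variance of $L_t(f)$.

\begin{lem}\label{lem-mean}
For $t\ge1$ and $x\in\Z$ we have $|\Exp D_t(x)|\le C$. Hence
$D_t(x)=2\bar L_t(\one_{[x,\infty)})+O(1)$.
\end{lem}

\begin{proof}
Take logarithms in \eqref{BDR} and compare the coefficients of $s^2$. This gives
$\tr K_x^2=x+2\tr S_x=\Exp\mu_t(x)$. Since $K_x$ is self-adjoint, $\tr K_x^2$ is the
integral of the squared modulus of its kernel. Integrating first with $z/w=e^{iv}$
fixed, we find
\[
 \Exp\mu_t(x)=\frac1\pi\int_{-\pi}^\pi
 \frac{1-\cos(xv)J_0(4t\sin\frac v2)}{4\sin^2\frac v2}\,dv .
\]
On the other hand, \eqref{omega} and $|y|=\frac1\pi\int_\R(1-\cos yv)v^{-2}dv$ give
\[
 \omega_t(x)=\frac1\pi\int_\R\frac{1-\cos(xv)J_0(2tv)}{v^2}\,dv .
\]
Replacing $4\sin^2\frac v2$ by $v^2$ in the first integral, and discarding $|v|>\pi$
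in the second, changes each by $O(1)$. As $|J_0(r)|+|J_0'(r)|\le Cr^{-1/2}$, the
remaining difference is at most
\[
 C\int_0^\infty(tv)^{-1/2}\min(1,tv^3)\,v^{-2}\,dv .
\]
The substitution $v\to t^{-1/3}v$ shows that this is a finite constant.
\end{proof}

We now compare $S$ with a second projection. For a test function $f$, let
\[
 P_f=e^{f/2}S(Se^fS)^{-1}Se^{f/2},\qquad Q_f=1-P_f,
\]
where the inverse is taken on $\Ran S$. This is the orthogonal projection onto
$e^{f/2}\Ran S$. It is the kernel of the process tilted by $e^{L_t(f)}$; see
\cite{Bu}. Since $\det(1+(e^f-1)S)$ is the determinant of $Se^fS$ on $\Ran S$,
differentiation gives
\begin{equation}\label{deriv}
 \frac d{du}\Big|_{u=0}\Lambda(f+ug)=\tr g(P_f-S),\qquad
 \frac d{du}\Big|_{u=0}P_{f+ug}=\tfrac12(Q_fgP_f+P_fgQ_f).
\end{equation}
Thus the Hessian of $\Lambda$ at $f$ is
$(g,h)\mapsto\tr\bigl((Q_fgP_f)^*Q_fhP_f\bigr)$.

Let $Y$ be a bounded operator. Because $Q_fe^{f/2}S=0$, we have
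\[
 Q_fYP_f=Q_fe^{f/2}\cdot(1-S)e^{-f/2}Ye^{f/2}S\cdot(Se^fS)^{-1}Se^{f/2}.
\]
Hence, with $C$ depending only on $\|f\|$,
\begin{equation}\label{transfer}
 \|Q_fYP_f\|_2\le C\|(1-S)e^{-f/2}Ye^{f/2}S\|_2 .
\end{equation}
In particular $\|Q_fgP_f\|_2\le C\sigma(g)$ for every test function $g$.

\begin{lem}\label{lem-lip}
Fix $\Gamma$. For test functions with $\|f\|,\|g\|\le\Gamma$,
\[
 |\Lambda(f+g)-\Lambda(f)|\le C\sigma(g)\bigl(\sigma(f)+\sigma(g)\bigr).
\]
In particular $\Lambda(g)\le C\sigma(g)^2$.
\end{lem}

\begin{proof}
On bounded sets of test functions the Hessian is bounded by $C\sigma(g)\sigma(h)$.
The gradient of $\Lambda$ vanishes at $0$, so the derivative at $f+ug$ in the
direction $g$ is at most $C\sigma(g)\sigma(f+ug)$ in absolute value. Integrate over
$0\le u\le1$.
\end{proof}

\begin{thm}\label{thm-gauss}
Fix $\Gamma$. Let $f$ be a test function with $\|f\|\le\Gamma$, and suppose that
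$f=B+B^*$ for a Hilbert--Schmidt operator $B$. Set
$\varepsilon=\|(1-S)BS\|_2+\|[f,B]\|_2$. Then
\begin{equation}
 \bigl|\Lambda(f)-\tfrac12\sigma(f)^2\bigr|\le C\varepsilon\bigl(\sigma(f)+\varepsilon\bigr).
\end{equation}
\end{thm}

\begin{proof}
For $0\le u\le1$ write $P=P_{uf}$, $Q=1-P$ and
$V(u)=\frac{d^2}{du^2}\Lambda(uf)=\|QfP\|_2^2$. By Duhamel's formula,
$\|e^{-uf/2}Be^{uf/2}-B\|_2\le C\|[f,B]\|_2$. So \eqref{transfer} gives
$\|QBP\|_2\le C\varepsilon$. Also $\|QfP\|_2\le C\sigma(f)$ and $QB^*P=QfP-QBP$.
Since $\|PB^*P\|_2=\|PBP\|_2$, it follows that
\[
 \tr P[B,B^*]=\|QB^*P\|_2^2-\|QBP\|_2^2
 =V(u)+O\bigl(\varepsilon(\sigma(f)+\varepsilon)\bigr).
\]
Subtract the same relation at $u=0$, and use $[B,B^*]=[B,f]$:
\[
 V(u)-V(0)=\tr\bigl((P-S)[B,f]\bigr)+O\bigl(\varepsilon(\sigma(f)+\varepsilon)\bigr).
\]
By \eqref{deriv}, the difference of the two projections satisfies
$\|P-S\|_2\le C\sigma(f)$. So the trace is $O(\varepsilon\sigma(f))$. As
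$V(0)=\sigma(f)^2$, the result follows on integrating twice in $u$.
\end{proof}

\begin{rem}
The proof does not expand the determinant in powers of $f$. This is why $\Gamma$ may
be arbitrarily large. The maximum of the tableau will require $\Gamma$ larger than
$2\sqrt2\,\pi$.
\end{rem}

\section{Convergence of the maximum}\label{sec-max}

In this section we prove the main theorem, using Propositions~\ref{prop-upper}
and~\ref{prop-lower} from Section~\ref{sec-tail}.

\begin{thm}\label{thm-main}
For either choice of sign, as $n\to\infty$,
\begin{align}
 \frac1{\log n}\max_{x\in\R}\bigl(\pm\Delta_n(x)\bigr)&\to\frac1\pi,\label{main1}\\
 \frac1{\log n}\max_{1\le m\le n}\max_{x\in\R}\bigl(\pm\Delta_m(x)\bigr)
 &\to\frac{\sqrt2}\pi,\label{main2}
\end{align}
in probability and in $L^p$ for every $p<\infty$. Moreover, for fixed $0<a<1$,
\begin{equation}\label{main3}
 \frac1{\log n}\log\#\Bigl\{x\in\Z:\pm\Delta_n(x)\ge\frac a\pi\log n\Bigr\}
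 \to\frac{1-a^2}2
\end{equation}
in probability.
\end{thm}

\begin{proof}
Since $\Delta_m$ is $2$-Lipschitz, we may take $x\in\Z$. Let $R=(\log n)^{2/3}$. The
Chernoff bounds for a Poisson variable show that each of the events
\[
 \mathcal N\bigl((\sqrt m+R)^2\bigr)<m,\qquad
 \mathcal N\bigl((\sqrt m-R)_+^2\bigr)>m
\]
has probability at most $e^{-R^2/2}$. So with probability tending to one, none of them
occurs for $m\le n$. The diagrams $\lambda^{(m)}$ increase with $m$, and
$|\omega_t-\omega_{t'}|\le2|t-t'|$ by \eqref{omega}. Hence, for all $m\le n$ and
all $x$,
\begin{equation}\label{sandwich}
\begin{aligned}
 \Delta_m(x)&\le D_t(x)+2|t-\sqrt m|&&\text{if } t\ge\sqrt m+R,\\
 \Delta_m(x)&\ge D_t(x)-2|t-\sqrt m|&&\text{if } 0\le t\le(\sqrt m-R)_+ .
\end{aligned}
\end{equation}
We will always take $|t-\sqrt m|\le R+1=o(\log n)$. Also $T=\sqrt n+O(R)$ below, so
that $\log T=\frac12\log n+o(1)$.

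{\bf (a) Upper bounds.}
The function $\mu_t(x)-|x|$ is nonnegative and nonincreasing on $x\ge0$, and similarly
on $x\le0$. Therefore
\[
 0\le D_t(x)\le\max_\pm D_t(\pm\lceil2t\rceil),\qquad |x|\ge\lceil2t\rceil .
\]
For \eqref{main1} we must then control $O(T)$ values of $D_t(x)$, at the two times
$t=\sqrt n\pm R$. For \eqref{main2} we must control $O(T^2)$ values, at integer times
$t\le T$. By \eqref{upper} and a union bound, with probability tending to one these
values are less than $\frac{2a}\pi\log T$ in modulus, for any $a>1$ in the first case
and any $a>\sqrt2$ in the second. The upper bound in \eqref{main3} follows from
\eqref{upper} and Markov's inequality. Here the points $|x|\ge\lceil2t\rceil$ do not
contribute, because $D_t(\pm\lceil2t\rceil)/\log T\to0$ in probability by
\eqref{upper}.

{\bf (b) Lower bounds.}
For \eqref{main1} and \eqref{main3}, apply Proposition~\ref{prop-lower} with $k=1$ and
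$T=\sqrt n\mp R$, and use \eqref{sandwich}. For \eqref{main2}, apply it with $k=2$ and
$T=\sqrt n-R-1$. For every $t\in[T/2,T]$ there are integers $m^\pm\le n$ with
$R\le\pm(\sqrt{m^\pm}-t)\le R+1$. Then \eqref{sandwich} gives
$\pm\Delta_{m^\pm}\ge\pm D_t-2R-2$.

{\bf (c) Moments.}
The event $\mathcal N(m)=m$ has probability at least $c/\sqrt m$ and is independent of
$\lambda^{(m)}$. On it, $D_{\sqrt m}=\Delta_m$. Also $\Delta_m(x)=0$ for $|x|\ge2n$.
Thus \eqref{crude} gives
\[
 \Prob\Bigl(\max_{m\le n}\max_{x\in\Z}|\Delta_m(x)|\ge r\Bigr)\le Cn^Ce^{-r/2},
 \qquad r\ge0 .
\]
So the left sides of \eqref{main1} and \eqref{main2} are bounded in every $L^p$, and
convergence in probability implies convergence in $L^p$.
\end{proof}

\begin{rem}
Only the leading order is obtained here. The analogy with \cite{PZ,CMN} suggests that
the next term is a negative multiple of $\log\log n$. We do not prove this.
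\end{rem}

\section{Tail estimates}\label{sec-tail}

Fix a smooth nondecreasing function $\Theta$, equal to $0$ on $(-\infty,1]$ and to $1$
on $[2,\infty)$. Given a center $y\in\Z$, set
\[
 F_a(x)=\Theta\bigl((x-y)/a\bigr),\qquad a>0 .
\]
On $\Z$ we have $F_{1/2}=\one_{[y+1,\infty)}$. For $0\le y<2t$, let
\begin{equation}
 d=2t-y,\qquad \xi=\sqrt{d/t}\le\sqrt2 .
\end{equation}
Thus $d$ is the distance to the edge, and $\xi$ is the order of the density of points
near $y$. We call $y$ \emph{regular} if $\xi d\ge32$. In that case let $a_-$ be the
smallest power of $2$ with $a_-\ge1/\xi$, and let $a_+$ be the largest power of $2$
with $a_+\le d/8$. Then $1\le a_-\le a_+$.

The next two statements are proved in Sections~\ref{sec-exp} and~\ref{sec-two}.

\begin{prop}\label{prop-exp}
Fix $p\ge1$ and $\Gamma$. Let $y$ be regular, let
$a_-=a_0\le a_1\le\dots\le a_p=a_+$ be powers of $2$, and let
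\[
 f=\gamma'(F_{1/2}-F_{a_-})+\sum_{i=0}^{p-1}\gamma_i(F_{a_i}-F_{a_{i+1}})
 +\gamma''F_{a_+},
\]
where all coefficients lie in $[-\Gamma,\Gamma]$. Then as $t\to\infty$, uniformly in
these data,
\begin{equation}
 \Lambda(f)=\frac1{4\pi^2}\sum_{i=0}^{p-1}\gamma_i^2\log\frac{a_{i+1}}{a_i}+o(\log t).
\end{equation}
\end{prop}

\begin{lem}\label{lem-dec}
Fix $\Gamma$, and let $T$ be large and $t,t'\in[T/2,T]$. Let $f,f'$ be supported in
$[0,T/2]$ and bounded by $\Gamma$, and let $\supp f'$ have at most $\ell$ points.
Suppose that $r\ge\max(\ell,1)$, and that either $|t-t'|\ge r$ or the supports of $f$
and $f'$ are at distance at least $r$. Then
\begin{equation}
 \Exp e^{L_t(f)+L_{t'}(f')}=\bigl(1+O(\ell/r)\bigr)\Exp e^{L_t(f)}\Exp e^{L_{t'}(f')} .
\end{equation}
\end{lem}

The case $p=1$ of Proposition~\ref{prop-exp}, together with Lemma~\ref{lem-mean},
gives \eqref{intro-det}. We now derive the two estimates used in
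Section~\ref{sec-max}.

\begin{prop}\label{prop-upper}
Fix $a>0$. As $T\to\infty$, uniformly in $1\le t\le T$ and $x\in\Z$,
\begin{equation}\label{upper}
 \Prob\Bigl(|D_t(x)|\ge\frac{2a}\pi\log T\Bigr)\le T^{-a^2+o(1)} .
\end{equation}
Also, for all $t\ge1$, $x\in\Z$ and $r\ge0$,
\begin{equation}\label{crude}
 \Prob(|D_t(x)|\ge r)\le Ct^Ce^{-r/2}.
\end{equation}
\end{prop}

\begin{proof}
Transposition preserves the law of $\mu_t$, and $D_t$ is Lipschitz. So we may assume
$x=y+1$ with $y\ge0$. We claim that for fixed $\gamma\in\R$,
\begin{equation}\label{onepoint}
 \Lambda(\gamma\one_{[x,\infty)})\le\Bigl(\frac{\gamma^2}{4\pi^2}+o(1)\Bigr)\log t+C,
\end{equation}
where $o(1)$ is bounded and tends to zero as $t\to\infty$.

If $t$ is large and $y$ is regular, this follows from Proposition~\ref{prop-exp},
because $a_+/a_-\le t$. Otherwise $t$ is bounded or $x\ge2t-Ct^{1/3}$. In either case
$\omega_t(x)-x\le C$. Then \eqref{sigma} and Lemma~\ref{lem-mean} give
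$\sigma(\one_{[x,\infty)})^2\le\tr S_x\le C$, and Lemma~\ref{lem-lip} applies.

Now use Lemma~\ref{lem-mean} and the exponential Chebyshev inequality, with
$\gamma=\pm2\pi a$ for \eqref{upper} and $\gamma=\pm1$ for \eqref{crude}.
\end{proof}

For the lower bound define the sets of space-time points
\[
 \mathcal U_1=\{T\}\times\bigl([0,T/4]\cap\Z\bigr),\qquad
 \mathcal U_2=\bigl([T/2,T]\cap\Z\bigr)\times\bigl([0,T/4]\cap\Z\bigr).
\]

\begin{prop}\label{prop-lower}
Fix $k\in\{1,2\}$, $0<a<\sqrt k$, $\epsilon>0$ and a sign. With probability tending to
one as $T\to\infty$, there are at least $T^{k-a^2-\epsilon}$ points
$(t,y)\in\mathcal U_k$ such that $\pm D_t(y+1)\ge\frac{2a}\pi\log T$.
\end{prop}

\begin{proof}
At every point of $\mathcal U_k$ the center $y$ is regular, $a_-=1$, and $a_+$ is of
order $T$. Fix a large integer $p$ and put $q=p-5$. Let $\ell_i$ be the largest power
of $2$ not exceeding $T^{i/p}$. For $u=(t,y)\in\mathcal U_k$ and $1\le i\le q-1$, set
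\[
 Y_i(u)=\pm\bar L_t(F_{\ell_i}-F_{\ell_{i+1}}),\qquad
 G_u=\sum_{i=1}^{q-1}Y_i(u),\qquad V=\frac{\log T}{2\pi^2p}.
\]
The test function of $Y_i(u)$ is supported in $(y+\ell_i,y+2\ell_{i+1})$. By
Proposition~\ref{prop-exp}, for fixed $\gamma_i$ and uniformly in $u$,
\begin{equation}\label{lap}
 \log\Exp\exp\sum_i\gamma_iY_i(u)=\frac V2\sum_i\gamma_i^2+o(\log T).
\end{equation}
Choose $b\in(a,\sqrt k)$ and put $\gamma=2\pi b$. Choose $\eta>0$ so small that
$\alpha:=b^2(1+2\eta/\gamma)<k$. Define
\[
 A_u=\{|Y_i(u)-\gamma V|\le\eta V\text{ for all }i\},\qquad
 w_u=\one_{A_u}\frac{e^{\gamma G_u}}{\Exp e^{\gamma G_u}},\qquad
 Z=\frac1{|\mathcal U_k|}\sum_uw_u .
\]
On $A_u$ we have, for each $i$,
\begin{equation}\label{barrier}
 e^{\gamma Y_i(u)-\gamma^2V/2}\le T^{\alpha/p}.
\end{equation}

{\bf (a) First moment.}
The indicator of the complement of $A_u$ is at most the sum, over $i$ and over
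$\varsigma=\pm1$, of $e^{\varsigma\eta(Y_i(u)-\gamma V)-\eta^2V}$. Hence by
\eqref{lap},
\[
 0\le1-\Exp w_u\le2q\,e^{-\eta^2V/2+o(\log T)}\to0 .
\]

{\bf (b) Second moment.}
For $u=(t,y)$ and $u'=(t',y')$, let $r=\max(|t-t'|,|y-y'|)$.

Suppose first that $r\ge\ell_{q+1}$. The test functions of $G_u$ and $G_{u'}$ are
supported in intervals of length $2\ell_q=o(r)$. Dropping the indicators and applying
Lemma~\ref{lem-dec} with $r/2$, we get $\Exp w_uw_{u'}\le1+o(1)$.

Next suppose that $\ell_j\le r<\ell_{j+1}$ with $1\le j\le q$, or that $r<\ell_1$, in
which case we put $j=0$. In $w_{u'}$ we keep the factors with $i\le j-2$. In $w_u$ we
keep those with $i\le j-2$ or $i\ge j+2$. At most $q-j+4=p-j-1$ factors are left, and
we bound each of them by \eqref{barrier}.

If $j\le2$, no factor of $w_{u'}$ is kept. If $j\ge3$, the two test functions which
are kept are supported in
\[
 (y',y'+2\ell_{j-1})\qquad\text{and}\qquad(y,y+2\ell_{j-1})\cup(y+\ell_{j+2},T/2].
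\]
Either $|t-t'|=r$, or these sets are at distance at least $r/2$. So
Lemma~\ref{lem-dec} applies. In both cases \eqref{lap} gives
\[
 \Exp w_uw_{u'}\le T^{\alpha(p-j-1)/p+o(1)} .
\]
The proportion of pairs with $r<\ell_{j+1}$ is $O(T^{-k(p-j-1)/p})$. Since $\alpha<k$
and $p-j-1\ge4$, these pairs contribute $o(1)$ to $\Exp Z^2$. Thus
$\Exp Z^2\le1+o(1)$, and with (a) we conclude that $Z\to1$ in $L^2$.

{\bf (c) Conclusion.}
By \eqref{lap} and \eqref{barrier}, $w_u\le T^\alpha$ for large $T$. So when
$Z\ge1/2$, the event $A_u$ occurs for at least $cT^{k-\alpha}$ points $u$. At each of
them,
\[
 G_u\ge\Bigl(1-\frac6p\Bigr)\frac{\gamma-\eta}{2\pi^2}\log T .
\]
By Lemma~\ref{lem-mean}, $\pm D_t(y+1)=2G_u\pm2E_u+O(1)$, where
$E_u=\bar L_t(F_{1/2}-F_{\ell_1}+F_{\ell_q})$. Proposition~\ref{prop-exp} gives
$\Exp\exp(\pm2\pi\sqrt p\,E_u)=T^{6+o(1)}$. Therefore
\[
 \Prob\bigl(|E_u|>2p^{-1/2}\log T\bigr)\le T^{6-4\pi+o(1)}=o(T^{-2}),
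\]
and with probability tending to one $|E_u|\le2p^{-1/2}\log T$ for all $u$. Since
$\gamma/\pi^2=2b/\pi$, the proposition follows on taking $b$ close to $a$, then $\eta$
small, and then $p$ large.
\end{proof}

\section{Exponential moments}\label{sec-exp}

This section is devoted to Proposition~\ref{prop-exp}. Throughout, $t$ is large and
$y$ is regular.

We use two classical estimates for Bessel functions (see \cite[Chapters 10 and 11]{Ol}).
First, for $\nu\ge0$, put $\rho_\nu=|2t-\nu|+t^{1/3}$ and
$e_\nu=\exp(-c(\nu-2t)_+t^{-1/3})$. Then
\[
 |J_\nu|\le Ct^{-1/4}\rho_\nu^{-1/4}e_\nu,\qquad
 |J_\nu'|\le Ct^{-3/4}\rho_\nu^{1/4}e_\nu .
\]
Summing, and using $\sum_\nu J_\nu^2=1$ and $\sum_\nu(J_\nu')^2\le1$ when $r>t$, we get
\begin{equation}\label{B1}
 \sum_{\nu\ge2t-r}J_\nu^2\le C\Bigl(\frac rt\Bigr)^{1/2},\qquad
 \sum_{\nu\ge2t-r}(J'_\nu)^2\le C\Bigl(\frac rt\Bigr)^{3/2},\qquad r\ge t^{1/3}.
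\end{equation}
Second, let $\theta_\nu=\arccos(\nu/2t)$ and $\Phi(\nu)=2t\sin\theta_\nu-\nu\theta_\nu$,
so that $\Phi'(\nu)=-\theta_\nu$. In the \emph{window} $|\nu-y|\le d/2$ we have
$c\xi\le\theta_\nu\le\min(C\xi,2\pi/3)$. For integer $\nu$ in the window, Debye's
stationary phase formulae read
\begin{equation}\label{B2}
\begin{aligned}
 J_\nu&=(\pi t\sin\theta_\nu)^{-1/2}
 \Bigl[\cos\bigl(\Phi(\nu)-\tfrac\pi4\bigr)+O\bigl((\xi d)^{-1}\bigr)\Bigr],\\
 J'_\nu&=-(\pi t/\sin\theta_\nu)^{-1/2}
 \Bigl[\sin\bigl(\Phi(\nu)-\tfrac\pi4\bigr)+O\bigl((\xi d)^{-1}\bigr)\Bigr].
\end{aligned}
\end{equation}

The proposition follows from two lemmas.

\begin{lem}\label{lem-var}
We have $\sigma(F_{1/2}-F_{a_-})+\sigma(F_{a_+})\le C$. Fix $p$ and $\Gamma$, and let
$f=\sum_{i=0}^{p-1}\gamma_i(F_{a_i}-F_{a_{i+1}})$ with $|\gamma_i|\le\Gamma$ and
$a_-\le a_0\le\dots\le a_p\le a_+$. Then
\begin{equation}
 \sigma(f)^2=\frac1{2\pi^2}\sum_{i=0}^{p-1}\gamma_i^2\log\frac{a_{i+1}}{a_i}
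 +O\bigl(\sqrt{\log t}\bigr).
\end{equation}
\end{lem}

\begin{lem}\label{lem-split}
Fix $\delta>0$ and $\Gamma$. Put $f_\ell=F_\ell-F_{2\ell}$, and let
$f=\sum_\ell c_\ell f_\ell$, where $|c_\ell|\le\Gamma$ and $\ell$ runs over the powers
of $2$ with $t^\delta/\xi\le\ell\le d/16$. Then $f=B+B^*$ for a Hilbert--Schmidt
operator $B$ with
\begin{equation}
 \|(1-S)BS\|_2+\|[f,B]\|_2\le Ct^{-\delta/4}(\log t)^3 .
\end{equation}
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop-exp}]
Fix $\delta\in(0,1)$, and write the middle sum in $f$ as $\sum_\ell c_\ell f_\ell$
over the powers of $2$ in $[a_-,a_+/2]$. Let $\tilde f$ consist of the terms with
$\ell\ge t^\delta/\xi$. By Lemma~\ref{lem-var},
\[
 \sigma(\tilde f)^2\le C\log t,\qquad
 \sigma(f-\tilde f)^2\le C\delta\log t+o(\log t),
\]
with $C$ independent of $\delta$. So Lemma~\ref{lem-lip} gives
$|\Lambda(f)-\Lambda(\tilde f)|\le C\sqrt\delta\log t+o(\log t)$.

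By Lemma~\ref{lem-split} and Theorem~\ref{thm-gauss},
$\Lambda(\tilde f)=\frac12\sigma(\tilde f)^2+o(1)$. By Lemma~\ref{lem-var} again, this
differs from the asserted main term by at most $C\delta\log t+o(\log t)$. As $\delta$
is arbitrary, the proof is complete.
\end{proof}

\subsection*{The variance and the proof of Lemma~\ref{lem-var}}

The function $F_{1/2}-F_{a_-}$ is supported on $O(1/\xi)$ points $x>y$. At these
points $S(x,x)\le C\xi$ by \eqref{B1}. So its variance is bounded, by \eqref{sigma}.

Inserting $J_{\nu+1}=\frac\nu{2t}J_\nu-J'_\nu$ in \eqref{CD} gives
\[
 S(x,x')=S^\circ(x,x')-\tfrac12J_xJ_{x'},\qquad
 S^\circ(x,x')=t\,\frac{J'_xJ_{x'}-J_xJ'_{x'}}{x-x'} .
\]
Since $\sum J_x^2J_{x'}^2=1$, replacing $S$ by $S^\circ$ in the sum \eqref{sigma}
changes $\sigma$ by $O(1)$. It is therefore enough to evaluate that sum with
$S^\circ$, up to $O(1)$, for $f$ and for $F_{a_+}$. Only pairs $x>x'$ with $x>y$
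contribute.

{\bf Distant pairs.}
Consider the pairs with $r\le x-x'<2r$, where $r=2^id/8$ and $i\ge0$. Here $x>2t-d$
and $x'\ge2t-10r$. By \eqref{B1}, the sum of $S^\circ(x,x')^2$ over these pairs is at
most
\[
 C\frac{t^2}{r^2}\Bigl(\xi^3\Bigl(\frac rt\Bigr)^{1/2}
 +\xi\Bigl(\frac rt\Bigr)^{3/2}\Bigr)\le C2^{-i/2}.
\]
So the pairs with $x-x'\ge d/8$ contribute $O(1)$ in total.

Every other contributing pair lies in the window. There \eqref{B2} gives
\begin{equation}\label{sine}
 S^\circ(x,x')=\frac1{\pi(x-x')}\Bigl[\sin\bigl(\Phi(x')-\Phi(x)\bigr)
 +O\Bigl(\frac{x-x'}d+\frac1{\xi d}\Bigr)\Bigr].
\end{equation}
In particular $|S^\circ(x,x')|\le C/(x-x')$.

{\bf Pairs with $x'>y$.}
For every $a\ge1$,
\[
 \sum_{x>x'>y}\frac{(F_a(x)-F_a(x'))^2}{(x-x')^2}\le C .
\]
Indeed, for $x\le y+4a$ there are $O(a^2)$ terms, each of size $O(a^{-2})$. For
$x>y+4a$ only the $O(a)$ points $x'\le y+2a$ contribute, and each contributes
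$O(1/a)$. So these pairs give $O(1)$.

{\bf Pairs with $x'\le y<x$.}
For $F_{a_+}$, such a pair contributes only if $x-x'\ge a_+\ge d/16$. The total is
$O(1)$, and thus $\sigma(F_{a_+})\le C$.

For $f$, write $x=y+v$, where $a_-\le v\le d/4$. Square \eqref{sine} and use
$\sin^2=\frac12-\frac12\cos2(\cdot)$. In the window, $2\Phi'$ is monotone and stays at
distance at least $c\xi$ from $2\pi\Z$. By the Kusmin--Landau inequality
\cite[Theorem 2.1]{GK}, the sums of $e^{2i\Phi(x')}$ over subintervals of the window
are $O(1/\xi)$. Summation by parts now gives
\[
 \sum_{x-d/8<x'\le y}S^\circ(x,x')^2=\frac1{2\pi^2v}
 +O\Bigl(\frac1{\xi v^2}+\frac1d\log\frac dv\Bigr).
\]
The error terms have bounded sum over $1/\xi\le v\le d/4$. Finally
$f(y+v)=\gamma_i$ for $2a_i\le v\le a_{i+1}$, so that
\[
 \sum_v\frac{f(y+v)^2}v=\sum_i\gamma_i^2\log\frac{a_{i+1}}{a_i}+O(1).
\]
This proves the lemma. \qed

\subsection*{The splitting and the proof of Lemma~\ref{lem-split}}

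For an operator $Y$ write $Y_{jk}=\langle\psi_j,Y\psi_k\rangle$ and
$Y(\tau)=e^{i\tau H}Ye^{-i\tau H}$. We will take for $B$ a smoothed triangular part of
the matrix $(f_{jk})$. Note that $f_\ell$ is supported in
$(y+\ell,y+4\ell)\subset(y,y+d/4)$, and that there are $O(\log t)$ values of $\ell$.

{\bf Step 1: commutators in operator norm.}
By \eqref{HU}, $U(\tau)=e^{i\tau}U$. Since $X=t(U+U^{-1})-H$,
\[
 X(\tau)-X=t\bigl((e^{i\tau}-1)U+(e^{-i\tau}-1)U^{-1}\bigr).
\]
As $[U,X]=U$, both $X(\tau)-X$ and $[X(\tau),X]$ have norm at most $2t|\tau|$. By
Duhamel's formula,
\[
 \|e^{ivX(\tau)}-e^{ivX}\|\le2t|\tau v|,\qquad
 \|[e^{ivX(\tau)},e^{iv'X}]\|\le2t|\tau vv'| .
\]
Each $f_\ell$ is a dilate by $\ell$ of one smooth compactly supported function. So
$f_\ell(x)=\int\hat f_\ell(v)e^{ivx}dv$ with $\int|v\hat f_\ell(v)|dv\le C/\ell$. It
follows that
\begin{equation}\label{opnorm}
 \|f_\ell(\tau)-f_\ell\|\le C\min\Bigl(1,\frac{t|\tau|}\ell\Bigr),\qquad
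 \|[f_{\ell'},f_\ell(\tau)]\|\le C\frac{t|\tau|}{\ell\ell'} .
\end{equation}

{\bf Step 2: a cutoff in $j$.}
Let $S'$ be the projection onto the span of $\{\psi_j\}_{j>-d/4}$, and let $I_\ell$
be the indicator function of $\supp f_\ell$. By \eqref{B1},
\begin{equation}\label{rank}
 \|I_\ell S'\|_2^2\le C\xi\ell .
\end{equation}
Using $J_{\nu+1}-J_{\nu-1}=-2J'_\nu$, we compute
\begin{multline*}
 ([H,f_\ell]\psi_j)(x)=-2t\bigl(f_\ell(x+1)-f_\ell(x)\bigr)J'_{x+j}\\
 +t\bigl(f_\ell(x+1)-2f_\ell(x)+f_\ell(x-1)\bigr)J_{x+j-1}.
\end{multline*}
Hence by \eqref{B1}, and because $\xi\ell\ge1$ and $d=t\xi^2$,
\begin{equation}\label{kinetic}
 \sum_{k>-d/4}\sum_j(j-k)^2|(f_\ell)_{jk}|^2=\|[H,f_\ell]S'\|_2^2
 \le Ct^2\Bigl(\frac{\xi^3}\ell+\frac\xi{\ell^3}\Bigr)\le\frac{Cd^2}{\xi\ell}.
\end{equation}
Define $\chi\psi_j=\chi_j\psi_j$, where $\chi_j=0$ for $j\le-d/4$, $\chi_j=1$ for
$j\ge-d/8$, and $\chi_j$ is linear in between. The entry
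$[f_\ell,\chi]_{jk}=(f_\ell)_{jk}(\chi_k-\chi_j)$ vanishes unless $\max(j,k)>-d/4$,
and $|\chi_k-\chi_j|\le8|j-k|/d$. So \eqref{kinetic} implies
\begin{equation}\label{chi}
 \|[f_\ell,\chi]\|_2\le C(\xi\ell)^{-1/2}\le Ct^{-\delta/2}.
\end{equation}

{\bf Step 3: definition of $B$.}
Let $\kappa$ be the Fourier transform of a smooth even probability density supported
in $[-1,1]$, so that $\kappa(0)=1$. The function
\[
 h(v)=\int_\R\sin(v\tau)\,\frac{\kappa(\tau)}{\pi\tau}\,d\tau
\]
is odd and nondecreasing, and it equals $1$ for $v\ge1$. Put $M=t^{\delta/4}$ and
$\tau_\ell=M\ell/(t\xi)$, and define
\begin{equation}\label{W}
 W_\ell=\int_\R\frac{f_\ell(\tau)-f_\ell(-\tau)}{2i}\,
 \frac{\kappa(\tau/\tau_\ell)}{\pi\tau}\,d\tau .
\end{equation}
Then $(W_\ell)_{jk}=h((j-k)\tau_\ell)(f_\ell)_{jk}$. So $W_\ell$ is Hilbert--Schmidt and
$W_\ell^*=-W_\ell$. By \eqref{opnorm}, $\|W_\ell\|\le C\log t$. Set
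\[
 B_\ell=\tfrac12(f_\ell+\chi W_\ell\chi),\qquad B=\sum_\ell c_\ell B_\ell .
\]
Then $B+B^*=f$.

{\bf Step 4: the operator $(1-S)BS$.}
For $j\le0<k$,
\[
 (B_\ell)_{jk}=\tfrac12(f_\ell)_{jk}\bigl(1-\chi_jh((k-j)\tau_\ell)\bigr).
\]
This is at most $|(f_\ell)_{jk}|$ in modulus, and it vanishes unless $j<-d/8$ or
$k-j<1/\tau_\ell$.

The entries with $j<-d/8$ have $k-j>d/8$. By \eqref{kinetic}, their squares add up to
at most $C/(\xi\ell)$.

There are at most $\tau_\ell^{-2}$ entries with $k-j<1/\tau_\ell$. We have
$1/\tau_\ell=d/(M\xi\ell)\le d/8$. So for these entries and for $x\in\supp f_\ell$,
both $x+j$ and $x+k$ lie in the window. By \eqref{B2},
\[
 |(f_\ell)_{jk}|\le\sum_{x\in\supp f_\ell}|J_{x+j}J_{x+k}|\le\frac{C\ell}{t\xi}
 =\frac{C\tau_\ell}M .
\]
Thus their squares add up to at most $CM^{-2}$. Altogether
$\|(1-S)B_\ell S\|_2\le Ct^{-\delta/4}$.

{\bf Step 5: the commutator $[f,B]$.}
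Since $f_{\ell'}$ and $f_\ell$ commute,
\[
 2[f_{\ell'},B_\ell]=[f_{\ell'},\chi]W_\ell\chi+\chi[f_{\ell'},W_\ell]\chi
 +\chi W_\ell[f_{\ell'},\chi].
\]
By \eqref{chi}, the first and third terms have Hilbert--Schmidt norm
$O(t^{-\delta/2}\log t)$.

For the second term, let $Y=[f_{\ell'},f_\ell(\tau)]$. We have
$(1-I_{\ell'})Y(1-I_{\ell'})=0$, and so $Y=I_{\ell'}Y+(1-I_{\ell'})YI_{\ell'}$. Since
$\chi=S'\chi=\chi S'$, the bounds \eqref{opnorm} and \eqref{rank} give
\[
 \|\chi Y\chi\|_2\le2\|I_{\ell'}S'\|_2\|Y\|
 \le C\sqrt{\xi\ell'}\,\frac{t|\tau|}{\ell\ell'} .
\]
Inserting this in \eqref{W}, we obtain
\[
 \|\chi[f_{\ell'},W_\ell]\chi\|_2\le C\sqrt{\xi\ell'}\,\frac{t\tau_\ell}{\ell\ell'}
 =\frac{CM}{\sqrt{\xi\ell'}}\le Ct^{-\delta/4}.
\]
Summing the estimates of Steps 4 and 5 over $\ell$ and $\ell'$ proves the lemma. \qed

\section{The two-time estimate}\label{sec-two}

Here we prove Lemma~\ref{lem-dec}. Let $\rho=\min(t/t',t'/t)$ and
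\[
 \rho^+_j=\rho^{j-1/2}\one_{j\ge1},\qquad\rho^-_j=\rho^{1/2-j}\one_{j\le0},\qquad
 \mathcal K^\pm(x,x')=\sum_{j\in\Z}\rho^\pm_jJ_{x+j}(2t)J_{x'+j}(2t').
\]
We use the following special case of the extended discrete Bessel kernel of Borodin
and Olshanski \cite{BO}; see also \cite{OR}. For $t\ne t'$, the point configurations
of $\mu_t$ and $\mu_{t'}$ together form a determinantal process on two copies of $\Z$.
The diagonal blocks $S_{11},S_{22}$ of its kernel are the projections $S$ at the times
$t$ and $t'$. One of the off-diagonal blocks $S_{12},S_{21}$ has the entries
$\mathcal K^+(x,x')$, and the other has the entries $-\mathcal K^-(x,x')$.

For $t=t'$ the hypothesis makes the two supports disjoint. The same description is
then valid on these supports, because $S(x,x')=\mathcal K^+(x,x')=-\mathcal K^-(x,x')$
for $x\ne x'$.

Put $g=e^f-1$ and $g'=e^{f'}-1$. Taking a Schur complement in the determinant for the
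joint expectation, we find
\begin{equation}\label{schur}
 \frac{\Exp e^{L_t(f)+L_{t'}(f')}}{\Exp e^{L_t(f)}\Exp e^{L_{t'}(f')}}
 =\det\bigl(1-G'S_{21}GS_{12}\bigr),
\end{equation}
where $G=(1+gS_{11})^{-1}g$ and $G'=(1+g'S_{22})^{-1}g'$. The identity
\[
 (1+gS)^{-1}=1-gS(Se^fS)^{-1}S
\]
shows that $\|G\|\le C$. Since also $G=g(1+S_{11}g)^{-1}$, the matrix $G$ is supported
on $\supp f\times\supp f$. The same holds for $G'$ and $f'$. We claim that
\begin{equation}\label{row}
 \sum_{x\in\supp f}\mathcal K^\pm(x,x')^2\le\frac Cr,\qquad x'\in\supp f' .
\end{equation}
Given the claim, the operator in \eqref{schur} has trace norm $O(\ell/r)$, and the
lemma follows.

To prove \eqref{row}, write $\rho_j=\rho_j^\pm$ and $b_j=J_{x'+j}(2t')$. For
$|\nu|\le3T/4$, both $J_\nu(2t)^2$ and $J_\nu(2t')^2$ are $O(1/T)$, by the Bessel
estimates of Section~\ref{sec-exp} and $J_{-\nu}=(-1)^\nu J_\nu$. Also
$1-\rho\ge|t-t'|/T$ and $\sum_jb_j^2=1$. Splitting the sum at $|j|=T/4$, we get for
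$t\ne t'$
\begin{equation}\label{time}
 \sum_{x\in\Z}\mathcal K^\pm(x,x')^2=\sum_j\rho_j^2b_j^2
 \le\frac C{T(1-\rho)}+\rho^{T/4}\le\frac C{|t-t'|}.
\end{equation}
This proves \eqref{row} when $|t-t'|\ge r$.

In the remaining case $|t-t'|<r$, and $|x-x'|\ge r$ for $x\in\supp f$. The recurrence
for Bessel functions gives
\[
 (x'-x)\mathcal K^\pm(x,x')=\sum_jc_jJ_{x+j}(2t),
\]
where
\[
 c_j=(t'\rho_j-t\rho_{j+1})b_{j+1}+(t'\rho_j-t\rho_{j-1})b_{j-1}.
\]
The terms $j=0$ and $j=1$ are $O(1)$, since $|c_j|\le C\sqrt T$ and
$|J_{x+j}(2t)|\le C/\sqrt T$ for these $j$. So they contribute at most
$C\sum_{|x-x'|\ge r}(x-x')^{-2}\le C/r$ to \eqref{row}.

For all other $j$, the numbers $\rho_{j-1},\rho_j,\rho_{j+1}$ either vanish or form a
geometric progression with ratio $\rho^{\pm1}$. Hence
\[
 |c_j|\le C|t-t'|\bigl(\rho_{j+1}|b_{j+1}|+\rho_{j-1}|b_{j-1}|\bigr),
\]
and \eqref{time} gives $\sum_{j\ne0,1}c_j^2\le C|t-t'|$. By the orthonormality of the
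$\psi_j$, these terms contribute at most $C|t-t'|/r^2\le C/r$. This proves
\eqref{row} and Lemma~\ref{lem-dec}. \qed

\section{Rigidity of the rows}\label{sec-rows}

Let $\bar N(x)=\frac12(\omega_{\sqrt n}(x)-x)$. By \eqref{omega},
\[
 \bar N'(x)=-\frac1\pi\arccos\frac x{2\sqrt n},\qquad|x|<2\sqrt n,
\]
and $\bar N$ decreases from $2\sqrt n$ to $0$ on this interval. For $0<k<2\sqrt n$,
define $x_k$ by $\bar N(x_k)=k$. The limit shape predicts the length $k+x_k$ for the
$k$th row.

\begin{cor}\label{cor-rows}
Fix $0<\epsilon\le\frac12$. As $n\to\infty$,
\begin{equation}
 \frac1{\log n}\;\max_{\epsilon\sqrt n\le k\le(2-\epsilon)\sqrt n}\;
 \arccos\Bigl(\frac{x_k}{2\sqrt n}\Bigr)\bigl|\lambda^{(n)}_k-k-x_k\bigr|\to\frac12
\end{equation}
in probability.
\end{cor}

\begin{proof}
Put $z_k=\lambda^{(n)}_k-k$. Since $N_{\lambda^{(n)}}(z_k)=k$, we have
$\Delta_n(z_k)=2(\bar N(x_k)-\bar N(z_k))$. By Theorem~\ref{thm-main} we may assume
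that $\max_x|\Delta_n(x)|\le\log n$. In the given range of $k$, the points
$x_k/\sqrt n$ stay in a compact subset of $(-2,2)$. Hence $z_k-x_k=O(\log n)$, and
Taylor's formula gives
\[
 \arccos\Bigl(\frac{x_k}{2\sqrt n}\Bigr)(z_k-x_k)=\frac\pi2\Delta_n(z_k)+o(1).
\]
The upper bound now follows from \eqref{main1}.

For the lower bound, part (b) of the proof of Theorem~\ref{thm-main} produces an
integer $x\in[1,\frac14\sqrt n+1]$ with $\Delta_n(x)\ge(\frac1\pi-o(1))\log n$. Let
$k=N_{\lambda^{(n)}}(x)=\bar N(x)+O(\log n)$. Since $\bar N(\frac14\sqrt n)>0.51\sqrt n$
and $\bar N(0)=\frac2\pi\sqrt n$, this $k$ lies in the given range. We have $z_k\ge x$,
the counting function equals $k$ at both points, and $\bar N$ is nonincreasing.
Therefore $\Delta_n(z_k)\ge\Delta_n(x)$, which completes the proof.
\end{proof}

\end{document}
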